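# Real analyticity and the Gaiotto–Moore–Neitzke equation for the map from stability conditions to Teichmüller space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Allegretti constructed a continuous map from the space of stability conditions of a triangulated surface to its enhanced Teichmüller space. He proved that $\log X_\gamma(R)=-R\operatorname{Re}Z_\gamma+o(1)$ along rays, and conjectured that the map is real analytic. We prove this conjecture, including where double poles degenerate to simple poles. We then show that for large $R$ the map is given exactly by the integral equation of Gaiotto, Moore and Neitzke, with no finiteness assumption on the BPS spectrum. As a consequence, the $o(1)$ is an explicit finite sum over short saddle connections, up to an error with twice the exponential decay rate.

## 1. Introduction

### 1.1. Setting

Let $(\mathbb S,\mathbb M)$ be a marked bordered surface, with $|\mathbb M|\ge3$ if the genus is zero. Let $\mathcal Q^\pm$ be the complex manifold of marked, signed GMN differentials [A1, §2]. These have simple zeros, and a pole of order one or two at each puncture $p$. The signing is a choice of residue $r_p=\pm4\pi i\sqrt{a_p}$, where $a_p$ is the coefficient of $dz^2/z^2$.

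Let $\mathcal T^\pm$ be the enhanced Teichmüller space, with the analytic structure given by shear coordinates. Using harmonic maps, Allegretti [A1] constructs a map
$$\Psi:\mathcal Q^\pm\to\mathcal T^\pm,$$
equivariant for the signed mapping class group. For an amenable surface with quiver with potential $(Q,W)$, the space $\mathcal Q^\pm$ is biholomorphic to the space $\Sigma(Q,W)$ of stability conditions modulo spherical twists. The space $\mathcal T^\pm$ is the positive part $\mathcal T(Q)$ of the cluster variety. Thus $\Psi$ becomes a map $\widehat\Psi:\Sigma(Q,W)\to\mathcal T(Q)$, and periods become central charges [A1, §8].

Let $\phi\in\mathcal Q^\pm$ be *complete*, that is, without simple poles. Let $\Gamma$ be its hat homology, $\langle\,,\rangle$ the intersection form, and $Z_\gamma=\int_\gamma\sqrt\phi$. Call $\theta\in\mathbb R$ *regular* if $e^{-2i\theta}\phi$ is saddle-free. All but countably many $\theta$ are regular.

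For regular $\theta$, the signed WKB triangulation of $e^{-2i\theta}\phi$ gives a chart
$$\ell^\theta:\mathcal T^\pm\to\operatorname{Hom}(\Gamma,\mathbb R).$$
Its value on the standard saddle class of a horizontal strip is the shear along the corresponding arc. The cluster coordinates are among the functions $\exp\ell^\theta_\gamma$; for the inner edge of a self-folded triangle, $\gamma$ is a sum of two standard classes. For $R>0$ and $\tau\in\mathbb R$ put
$$x^\theta(i\tau)=\ell^\theta\big(\Psi(R^2e^{-2i\tau}\phi)\big),\qquad x^{\rm sf}_\gamma(t)=-\tfrac R2\big(e^{-t}Z_\gamma+e^t\overline{Z_\gamma}\big).$$
If $\phi$ is saddle-free, put $X_\gamma(R)=\exp x^0_\gamma(0)$, and let $\|\gamma\|$ be the $\ell^1$ norm in the basis of standard saddle classes.

### 1.2. Previous results

The main theorems of [A1] state that $\Psi$ is continuous and that
$$\log X_\gamma(R)+R\operatorname{Re}Z_\gamma\to0\qquad(R\to\infty).$$
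Real analyticity is conjectured there, after Theorem 1.3.

Analytic dependence is known on compact surfaces; see [EL] and, for Higgs bundles, [I]. Wolf [Wo] treats the opening of nodes, and [CFW, H] contain regularity results for parabolic Higgs bundles. To my knowledge none of these covers $\Psi$.

Exponential estimates at large $R$ are known for harmonic maps and metrics [Mi, Mo], and for Hitchin's metric [DN1]. Gaiotto, Moore and Neitzke [GMN1, GMN2] predicted an exact integral equation for $x^\theta$. Dumas and Neitzke [DN2] call this prediction the *twistor Riemann–Hilbert conjecture* and test it numerically. There is rigorous work on the integral equation itself [FGS, FZ], and on the Riemann–Hilbert problem in the conformal limit [A3]. I know of no proof that the equation computes $\Psi$.

### 1.3. New results

**Theorem A.** *The map $\Psi$ is real analytic on all of $\mathcal Q^\pm$. Hence $\widehat\Psi$ is real analytic for every amenable surface.*

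The difficulty is at simple poles. The squared boundary length at $p$ is $8\pi^2(|a_p|-\operatorname{Re}a_p)$. So at a simple pole the holonomy is not even a differentiable function of the unsigned differential.

Call $\phi$ *generic* if classes with $\mathbb R$-linearly dependent periods are linearly dependent. For generic $\phi$ put
$$\Omega(\beta)=\#\{\text{non-closed saddle connections of class }\pm\beta\}-2\,\#\{\text{nondegenerate cylinders of class }\pm\beta\}.$$
These are the BPS invariants of [BS, A2]. Call $\beta$ *active* if $\Omega(\beta)\neq0$, and write $\vartheta_\beta=\arg Z_\beta$. Let $\Gamma_+$ be the set of active classes with $\vartheta_\beta\in(0,\pi)$. Let $\xi:\Gamma\to\{\pm1\}$ be the quadratic refinement of [A2]. It equals $-1$ on non-closed saddle connections and $+1$ on closed ones.

In Theorems B and C, assume that $(\mathbb S,\mathbb M)$ is not a once-punctured closed surface. Every amenable surface satisfies this.

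**Theorem B.** *Every complete saddle-free $\phi_0$ has a neighbourhood $\mathcal N$ and a number $R_0$ such that the following holds for all generic $\phi\in\mathcal N$ and all $R\ge R_0$.*

1. *For regular $\theta$, the function $x^\theta$ extends holomorphically to $|\operatorname{Im}t-\theta|<\pi/6$. For active $\beta$, the limit $\hat x_\beta=\lim_{\theta\to\vartheta_\beta}x^\theta_\beta$ exists. For $\gamma\in\Gamma$ and $\operatorname{Im}t=\theta$,*
$$x^\theta_\gamma(t)=x^{\rm sf}_\gamma(t)+\frac1{2\pi i}\sum_{\beta\in\Gamma_+}\Omega(\beta)\langle\gamma,\beta\rangle\int_{\mathbb R+i\vartheta_\beta}\frac{\log\big(1-\xi(\beta)e^{\hat x_\beta(t')}\big)}{\sinh(t'-t)}\,dt' .\tag{1}$$
*The sum converges absolutely.*
2. *For $\gamma\in\Gamma_+$, equation (1) also holds for $\hat x_\gamma$ on $\mathbb R+i\vartheta_\gamma$, with the terms $\langle\gamma,\beta\rangle=0$ omitted. The family $(\hat x_\beta)$ is the unique solution of this closed system with $\|\hat x_\beta-x^{\rm sf}_\beta\|_{H^1(\mathbb R+i\vartheta_\beta)}\le\|\beta\|$. Iteration starting from $x^{\rm sf}$ converges to it geometrically.*

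Equation (1) is the Gaiotto–Moore–Neitzke equation on the Hitchin section, with twistor parameter $\zeta=e^t$ and the terms $\pm\beta$ combined. By Theorem A, its solution at large $R$ determines $\Psi$ everywhere by analytic continuation.

The next result needs no genericity. We denote a saddle connection and its class by the same letter $\sigma$, oriented so that $\vartheta_\sigma\in(0,\pi)$. Its length is $|Z_\sigma|/2$.

**Theorem C.** *Let $\phi$ be complete and saddle-free, and let $m=\min_\sigma|Z_\sigma|$ over all saddle connections. For every $\gamma\in\Gamma$,*
$$\log X_\gamma(R)=-R\operatorname{Re}Z_\gamma-\sum_{\sigma:\,|Z_\sigma|<2m}\langle\gamma,\sigma\rangle\,\mathcal K(RZ_\sigma)+O(e^{-2mR}),\tag{2}$$
*where*
$$\mathcal K(Me^{i\vartheta})=\frac1{2\pi}\int_{\mathbb R}\frac{\sin\vartheta\cosh s}{\sinh^2s+\sin^2\vartheta}\,e^{-M\cosh s}\,ds .$$
*In particular,*
$$\log X_\gamma(R)+R\operatorname{Re}Z_\gamma=-\frac{e^{-mR}}{\sqrt{2\pi mR}}\Big(\sum_{|Z_\sigma|=m}\frac{\langle\gamma,\sigma\rangle}{\sin\vartheta_\sigma}+O(R^{-1})\Big).$$

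The rate is therefore exact whenever the shortest saddle connection is unique and pairs nontrivially with $\gamma$.

We do not prove (1) for small $R$. We also do not address the conjecture of [A1] on quivers that do not come from surfaces.

The local construction in §3 adapts the loop group method of [DPW] and the treatment of Delaunay ends in [KRS]; see also [HHT]. The strategy for Theorem B is the one proposed in [GMN2], and its proof uses the wall-crossing theorem of [A2].

## 2. Preliminaries

Let $S^\circ$ be the complement of the poles of $\phi$, and $\widetilde S$ its universal cover. We use three facts from [A1, §§4–6]; see also [Gu].

* **(F1)** There is an orientation-preserving harmonic diffeomorphism with Hopf differential $\phi$ from $S^\circ$ onto the interior of the marked surface $\Psi(\phi)$.
* **(F2)** A puncture $p$ becomes a cusp if $\operatorname{Re}r_p=0$. Otherwise it becomes a boundary geodesic of length $|\operatorname{Re}r_p|$, oriented according to the sign of $\operatorname{Re}r_p$.
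* **(F3)** A horizontal ray in $\widetilde S$ that tends to a boundary marked point develops to a curve converging to the corresponding ideal vertex. If $\phi$ is complete and saddle-free, this holds at all marked points, for the ideal vertices that define the shears of the signed WKB triangulation.

### 2.1. The Bochner equation

Write $\phi=\varphi\,dz^2$. The pulled-back hyperbolic metric is $g=|e^wdz+\bar\varphi e^{-w}d\bar z|^2$, where the conformal metric $h=e^{2w}|dz|^2$ satisfies
$$4w_{z\bar z}=e^{2w}-|\varphi|^2e^{-2w}.\tag{3}$$
The Jacobian is positive, so $h>|\phi|$ and $g\le4h$. The first inequality makes $h$ complete at poles of order at least two. The second makes it complete at simple poles.

If $k$ is a conformal metric with curvature $K_k$, then $e^{2v}k$ solves (3) exactly when
$$\Delta_kv=K_k+e^{2v}-|\phi|_k^2e^{-2v}.\tag{4}$$
Every solution of (3) has curvature at least $-1$. The next lemma is standard; compare [WA, Wo, Mi].

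**Lemma 1.**

(a) *$h$ is the only complete solution of (3) on $S^\circ$.*

(b) *Near a simple pole $z=0$, write $h=e^{2w}|d\omega|^2$ with $\omega=\log z$ and $s=\operatorname{Re}\omega$. Then $w+\log|s|$ is bounded.*

(c) *Write $h=e^{2u}|\phi|$. At flat distance $d\ge3$ from the zeros and simple poles, $|\nabla^ju|\le C_je^{-d}$ with universal constants.*

*Proof.* We use the Cheng–Yau maximum principle [CY]. On a complete surface with curvature bounded below, if $C\ge1$ and $\Delta v\ge e^{2v}-C$ wherever $v>0$, then $e^{2v}\le C$.

(a) If $e^{2v}h$ is another complete solution, then $\Delta_hv=e^{2v}-1+|\phi|_h^2(1-e^{-2v})$. Hence $v\le0$. By symmetry $v=0$.

(b) Let $k$ equal $|d\omega|^2/s^2$ near the pole and equal $h$ outside a slightly larger neighbourhood. Write $h=e^{2v}k$. Near the pole, $|\phi|_k$ is bounded and
$$\Delta_kv\ge e^{2v}-1-|\phi|_k,\qquad\Delta_h(-v)\ge e^{-2v}-1 .$$
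So both $v$ and $-v$ are bounded above.

(c) We have $u>0$ and $\Delta u=2\sinh2u$ on an immersed flat disc of radius $d$. On a unit disc, $\log\frac4{1-|z|^2}$ is a supersolution, so $u\le\log4$ wherever $d>1$. Since $\Delta u\ge4u$, comparison with the Bessel function $I_0(2|z|)$ gives $u\le\log4/I_0(2d-2)$. Interior elliptic estimates bound the derivatives. ∎

### 2.2. Flat connections

Put $H=\operatorname{diag}(1,-1)$ and $\zeta=e^t$. Equation (3) is the compatibility condition for $d\psi=A\psi$, where $A=U\,dz+V\,d\bar z$ and
$$U=\frac12\begin{pmatrix}w_z&\zeta^{-1}\varphi e^{-w}\\ \zeta^{-1}e^w&-w_z\end{pmatrix},\qquad V=\frac12\begin{pmatrix}-w_{\bar z}&\zeta e^w\\ \zeta\bar\varphi e^{-w}&w_{\bar z}\end{pmatrix}.\tag{5}$$
A change of coordinate acts by a diagonal unitary gauge transformation.

For $t=i\tau$, the fundamental solution $F$ on $\widetilde S$ takes values in $SU(1,1)$. The map $[F^{-1}e_1]$ to the Poincaré disc induces the metric $4|A_{21}|^2$. By Lemma 1(a), it is the developing map of $\Psi(e^{-2i\tau}\phi)$.

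Suppose that, for such $t$, a nonzero flat section $F\psi_0$ tends to zero along a curve. Then $\psi_0$ is null, and the Busemann function of $[\psi_0]$ tends to $-\infty$ along the developed curve. So *the developed curve converges to $[\psi_0]$*.

In a coordinate with $\phi=dz^2$, set
$$\chi=\frac1{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix}e^{uH/2}\psi .$$
The system becomes
$$d\chi=(-\Lambda H+E)\chi,\qquad\Lambda=\tfrac12(e^{-t}dz+e^td\bar z),$$
where $E$ is conjugate, by the constant matrix above, to
$$u_zH\,dz+\frac\zeta2\begin{pmatrix}0&e^{2u}-1\\e^{-2u}-1&0\end{pmatrix}d\bar z .$$
No $\zeta^{-1}$ occurs in $E$. Hence $|E|\le Ce^{-d}$ for $d\ge 3$, uniformly for $t$ in the half-strip
$$\Pi=\{\operatorname{Re}t<1,\ |\operatorname{Im}t|<\pi/3\}.$$
The change $z\mapsto-z$ exchanges $\chi_1$ and $\chi_2$, up to a factor $\pm i$.

For $0<\epsilon\le1/16$, an *$\epsilon$-region* is a convex set $W\subset\mathbb C$ with $W+\mathbb R_{\ge0}\subset W$, immersed in $\widetilde S$ so that $\phi=dz^2$, on which all entries of $E$ have norm at most $\epsilon$ for $t\in\Pi$.

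**Lemma 2.** *Let $W$ be an $\epsilon$-region and $t\in\Pi$. Up to scale there is a unique flat section with $|\chi_2/\chi_1|\le8\epsilon$ on $W$. It satisfies*
$$|d\log\chi_1+\Lambda|\le2\epsilon,\tag{6}$$
*and tends to zero as $z\to\infty$ in $W$ with $|\arg z|\le\pi/15$. Its line is holomorphic in $t$. Two regions that share a horizontal ray give the same line.*

*Proof.* The ratio $p=\chi_2/\chi_1$ satisfies
$$dp=2\Lambda p+E_{21}+(E_{22}-E_{11})p-E_{12}p^2.\tag{7}$$
In a direction $e^{i\delta}$ with $|\delta|\le\pi/12$, we have $\operatorname{Re}\Lambda=\operatorname{Re}\cosh(t-i\delta)>1/4$. So $|p|$ is strictly increasing in such a direction wherever $|p|=8\epsilon$. The disc $|p|\le8\epsilon$ is therefore preserved when we move backwards.

Fix $z_0\in W$ and take the solution with $p(z_0+n)=0$. For large $n$, any given point of $W$ is joined to $z_0+n$ by a segment in such a direction. A subsequential limit thus has $|p|\le8\epsilon$ on all of $W$.

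The identity $d\log\chi_1=-\Lambda+E_{11}+E_{12}p$ gives (6) and the decay. Two sections that decay along one ray have Wronskian zero. This proves uniqueness and the last claim. Holomorphy follows from uniqueness and Montel's theorem. ∎

## 3. Solutions near a simple pole

Fix a Hölder exponent $\alpha\in(0,1)$. Let $\mathcal O$ be the Banach space of functions that are holomorphic on the unit disc, are $C^{2,\alpha}$ on its closure, and vanish at $0$. Put $\mathbb A=\{1/4\le|z|\le1\}$, $\omega=\log z$ and $s=\operatorname{Re}\omega$.

For small $c\in\mathbb R$ and $\rho\in\mathbb C$, let $y(s)$ solve
$$y'=c(y^2-|\rho|^2),\qquad y(0)=1.$$
For $c>0$ and $s\le0$ we have
$$|\rho|<y\le1,\qquad y\ge(1+c|s|)^{-1},\tag{8}$$
with equality in the last inequality when $\rho=0$. Differentiation shows that $\log(cy)$ solves (3) in the coordinate $\omega$, with $\varphi=c^2\rho^2$.

**Proposition 3.** *For $(c,\rho,q,f)$ near $0$ in $\mathbb R\times\mathbb C\times\mathcal O\times\mathcal O$ there is a real function $\nu\in C^{2,\alpha}(\mathbb A)$ that depends real analytically on these parameters and vanishes for $c=0$. For $c>0$ it extends to a bounded function on $0<|z|\le1$, and*
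$$w=\log(cy)+\operatorname{Re}f+\nu\tag{9}$$
*solves (3) in the coordinate $\omega$, with $\varphi=c^2(\rho^2+q)$.*

*Proof.* **Loops.** Let $\mathcal W$ be the Banach algebra of $2\times2$ matrix loops $M=\sum M_k\zeta^k$, with norm $\sum|M_k|$, such that $M_k$ is diagonal for even $k$ and off-diagonal for odd $k$. Its traceless part is the direct sum of two closed real subalgebras:

* $\mathfrak b$, defined by $M_k=0$ for $k<0$ and $M_0\in\mathbb RH$;
* $\mathfrak u$, defined by $M_{-k}=-HM_k^*H$. These are the loops in $\mathfrak{su}(1,1)$.

By the inverse function theorem, each $G$ near $I$ with $\det G=1$ factors as
$$G=e^{-X}e^Y,\qquad X\in\mathfrak b,\quad Y\in\mathfrak u,$$
with $X,Y$ small and real analytic in $G$. Define $\nu(G)\in\mathbb R$ by $X_0=-\frac12\nu(G)H$.

**The radial frame.** For the solution $\log(cy)$, the matrices (5) are
$$U^0=\frac{y'}{4y}H+\frac c{2\zeta}\begin{pmatrix}0&\rho^2/y\\y&0\end{pmatrix},\qquad V^0=-\frac{y'}{4y}H+\frac{c\zeta}2\begin{pmatrix}0&y\\\bar\rho^2/y&0\end{pmatrix}.$$
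On $\mathbb A$ these formulas make sense, and are analytic, for all small real $c$. Put $D=(U^0-V^0)|_{s=0}$, and let $F^0$ be the fundamental solution with $F^0=I$ at $\omega=0$.

The connection is independent of $\operatorname{Im}\omega$, so $B^0=F^0e^{-\omega D}$ depends only on $s$. Applying $\partial_{\bar\omega}$ gives $(B^0)'=2V^0B^0$. Thus $B^0$ has no negative powers of $\zeta$, and its constant term is $y^{-H/2}$.

Take $|c|\le1/8$. Then $\|D\|\le1/4$. For $c>0$, (8) gives $\|V^0\|\le c$, and so
$$\|(B^0)^{\pm1}\|\le|z|^{-1/4}.\tag{10}$$

**A holomorphic perturbation.** Put
$$N(z)=\frac c{2\zeta}\begin{pmatrix}0&(\rho^2+q)e^{-f}-\rho^2\\e^f-1&0\end{pmatrix},$$
so that $N(0)=0$. Consider the equation
$$P(z)=I+\int_{-\infty}^0e^{-rD}(NP)(e^rz)\,e^{rD}\,dr.\tag{11}$$
On the $\mathcal W$-valued version of $\mathcal O$, the dilation by $e^r$ has norm at most $Ce^r$. Conjugation by $e^{rD}$ has norm at most $e^{2\|D\||r|}$. So the integral defines a bounded operator, analytic in $D$ for $\|D\|<1/2$.

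A Neumann series now solves (11). The solution is analytic in the parameters, and $P-I=O(c)$ in that space. It satisfies $zP'=[D,P]+NP$ and $\det P=1$. Hence $\Phi=Pe^{\omega D}$ satisfies $d\Phi=(D+N)\Phi\,d\omega$.

**Factorization.** Put $G=B^0P(B^0)^{-1}$ and $\nu=\nu(G)$. The map $G$ is analytic in the parameters and close to $I$ in the Banach algebra $C^{2,\alpha}(\mathbb A;\mathcal W)$. So $\nu$ is analytic with values in $C^{2,\alpha}(\mathbb A)$. It vanishes for $c=0$.

For $c>0$, (10) gives $\|G-I\|\le Cc|z|^{1/2}$ on the whole punctured disc. The factorization therefore exists there, and $\nu$ is bounded. Set
$$B=e^XB^0,\qquad F=B\Phi=e^YF^0 .$$
The constant term of $B$ is $e^{-\lambda H/2}$, where $\lambda=\log y+\nu$.

The second expression for $F$ shows that $dF\,F^{-1}$ takes values in $\mathfrak u$. The first gives
$$dF\,F^{-1}=dB\,B^{-1}+B(D+N)B^{-1}d\omega .$$
This has no powers of $\zeta$ below $\zeta^{-1}$, and the coefficient of $\zeta^{-1}$ is
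$$\frac c2\begin{pmatrix}0&(\rho^2+q)e^{-f-\lambda}\\e^{f+\lambda}&0\end{pmatrix}d\omega .$$
The $d\bar\omega$ part of its constant term is $-\frac12\lambda_{\bar\omega}H$.

Membership in $\mathfrak u$ determines the rest. The constant term is $\frac12(\lambda_\omega d\omega-\lambda_{\bar\omega}d\bar\omega)H$, the coefficient of $\zeta$ is the adjoint of that of $\zeta^{-1}$, and there are no other terms. The diagonal part of the Maurer–Cartan equation is then
$$4\lambda_{\omega\bar\omega}=c^2e^{2\operatorname{Re}f+2\lambda}-c^2|\rho^2+q|^2e^{-2\operatorname{Re}f-2\lambda}.$$
Since $\operatorname{Re}f$ is harmonic, this is (3) for the function (9). ∎

Now let $\phi_b$ be a holomorphic family in $\mathcal Q^\pm$ such that $\phi_0$ has a simple pole at the puncture $p$. Near $p$,
$$\phi_b=(\rho_b^2+q_b)\,d\omega^2,$$
where $\rho_b=r_p(b)/4\pi i$ and $q_b\in\mathcal O$ are holomorphic in $b$, and $\rho_0=0$. Let $e^{2w_0}|d\omega|^2$ be the complete solution for $\phi_0$.

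**Proposition 4.** *After rescaling $z$, there are solutions $\mathsf w(b,\eta)$ of (3) for $\phi_b$ on $0<|z|\le1$, defined for small $b$ and small $\eta\in C^{2,\alpha}(S^1)$, with these properties.*

1. *They are complete at $z=0$ and equal $w_0+\eta$ on $|z|=1$.*
2. *Their restrictions to $\mathbb A$ are real analytic in $(b,\eta)$, with values in $C^{2,\alpha}(\mathbb A)$.*
3. *$|\mathsf w(0,\eta)-w_0|\le\sup|\eta|$.*

*Proof.* Consider the translates $w_0(\omega+\log\varepsilon)+\log|\log\varepsilon|$ as $\varepsilon\to0$. By Lemma 1(b), on each compact subset of the cylinder they are eventually bounded by one fixed constant. They solve
$$4w_{\omega\bar\omega}=|\log\varepsilon|^{-2}e^{2w}-|\log\varepsilon|^2|q_0(\varepsilon z)|^2e^{-2w},$$
whose coefficients tend to zero in $C^\infty_{\rm loc}$. So they are precompact in $C^3_{\rm loc}$. Every limit is a bounded harmonic function on the cylinder, hence constant.

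Rescale $z$ so that the circle of radius $\varepsilon$ becomes the unit circle. Let $\log c_0$ be the mean of $w_0$ on that circle. Then $c_0\asymp1/|\log\varepsilon|$ and $\|q_0\|=O(\varepsilon)$. As $\varepsilon\to0$,
$$c_0\to0,\qquad q_0/c_0^2\to0,\qquad\|w_0-\log c_0\|_{C^{2,\alpha}(S^1)}\to0.\tag{12}$$

Apply Proposition 3 with parameters $(c,\rho_b/c,q_b/c^2,f)$, where $c=c_0e^a$. The solution (9) is complete at $0$ by (8). Its boundary value minus $\log c_0$ is
$$a+\operatorname{Re}f+\nu(c,\rho_b/c,q_b/c^2,f).$$
The map $(a,f)\mapsto a+\operatorname{Re}f$ is an isomorphism $\mathbb R\times\mathcal O\to C^{2,\alpha}(S^1)$, because the Hilbert transform is bounded on Hölder spaces. Also $\nu$ is $c$ times an analytic map. So at $b=0$ the last term is $O(c_0)$ in $C^1$ as a function of $(a,f)$, on a ball independent of $\varepsilon$.

By (12) and the contraction principle, for small $\varepsilon$ the boundary value $w_0$ is attained at a point where the derivative in $(a,f)$ is invertible. Fix such an $\varepsilon$. The analytic implicit function theorem gives properties 1 and 2.

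At $b=0$, the difference $\mathsf w(0,\eta)-w_0$ is bounded, by (8) and Lemma 1(b). Its absolute value is subharmonic, because the right side of (3) is increasing in $w$. The maximum principle for bounded subharmonic functions on a punctured disc gives property 3. ∎

## 4. Proof of Theorem A

Let $b$ be a holomorphic coordinate on $\mathcal Q^\pm$ centred at $\phi_0$. Every small deformation of the underlying pointed surface is induced by a smooth Beltrami differential supported in a fixed compact subset of $S^\circ$. By the Ahlfors–Bers theorem we may therefore work on one smooth surface, with
$$\phi_b=\varphi_b\,(dz+\mu_b\,d\bar z)^2 .$$
Here $\mu_b$ and $\varphi_b$ are smooth on $S^\circ$ and holomorphic in $b$, $\mu_0=0$, and $\mu_b$ vanishes near the poles.

Let $h_0=e^{2w_0}|dz|^2$ be the complete solution for $\phi_0$, and put $k_b=e^{2w_0}|dz+\mu_bd\bar z|^2$.

**Step 1: the metric is analytic in $b$.** At each simple pole of $\phi_0$, choose a disc $|z|\le1$ as in Proposition 4, on which $\mu_b=0$. Remove the discs $|z|<1/2$ from $S^\circ$ and call the result $S'$.

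By Lemma 1(c), $(S',h_0)$ has bounded geometry. We use uniform Hölder spaces on it. Near a pole of order at least two, $\phi_b/\phi_0$ is holomorphic in $(z,b)$ across the pole. So the coefficients of (4), for $k_b$ and $\phi_b$, are analytic in $b$ with values in these spaces. Define
$$\mathcal F(b,v)=\Big(\Delta_{k_b}v-K_{k_b}-e^{2v}+|\phi_b|_{k_b}^2e^{-2v},\ \ \big[v+w_0-\mathsf w(b,v|_{|z|=1})\big]_{|z|=1/2}\Big).$$
There is one boundary component for each simple pole, and there $w_0$ is written in the coordinate $\omega$. The map $\mathcal F$ is real analytic for small $b$ and small $v\in C^{2,\alpha}(S')$. It takes values in $C^\alpha(S')\times C^{2,\alpha}(\partial S')$, and $\mathcal F(0,0)=0$.

Its derivative in $v$ at the origin is
$$v\mapsto\big(\mathcal Lv,\ v|_{\partial S'}-T(v|_{|z|=1})\big),\qquad\mathcal L=\Delta_{h_0}-2(1+|\phi_0|^2_{h_0}),$$
where $T$ is $\partial_\eta\mathsf w(0,0)$ followed by restriction to $|z|=1/2$.

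By the maximum principle, exhaustion and Schauder estimates, $v\mapsto(\mathcal Lv,v|_{\partial S'})$ is an isomorphism. The function $\partial_\eta\mathsf w(0,0)\eta$ is annihilated by $\mathcal L$ on $\mathbb A$, and is bounded by $\sup|\eta|$ by Proposition 4(3). So $T$ does not increase the sup norm, and $T$ is compact by interior estimates. The derivative is therefore Fredholm of index zero.

Let $v$ lie in its kernel. Then $|v|$ is bounded and subharmonic, and the ends of $S'$ are conformally punctured discs. If $\partial S'\neq\emptyset$, it follows that
$$\sup_{S'}|v|=\sup_{\partial S'}|v|\le\sup_{|z|=1}|v| .$$
So $|v|$ has an interior maximum, and $\mathcal Lv=0$ forces $v=0$. If $\partial S'=\emptyset$, the derivative is just the isomorphism $\mathcal L$.

The implicit function theorem gives an analytic family $v_b$ with $\mathcal F(b,v_b)=0$. The solutions $w_0+v_b$ and $\mathsf w(b,v_b|_{|z|=1})$ agree on both boundary circles of $1/2\le|z|\le1$. By the maximum principle they agree on this annulus. They patch to a complete solution on $S^\circ$. By Lemma 1(a), this is the metric $h_b$ associated with $\Psi(\phi_b)$.

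**Step 2: the holonomy is analytic.** Write (5), at $t=0$, in the $h_b$-unit coframe $e^{w_0+v_b}(dz+\mu_bd\bar z)$. Its diagonal part is given by the Levi-Civita form, and its off-diagonal part is algebraic in the coframe and $\phi_b$. By Step 1 it is analytic in $b$, with values in continuous forms on compact subsets of $S'$. So parallel transport along each fixed compact path in $S'$ is analytic in $b$.

**Step 3: the ideal vertices are analytic.** At a puncture, let $M_b\in SU(1,1)$ be the peripheral holonomy, lifted to have positive trace. By (F2), for one fixed orientation of the peripheral loop, the vertex selected by the enhancement is
$$\ker\big(M_b-e^{\operatorname{Re}r_p(b)/2}I\big).$$
The matrix $M_b$ is hyperbolic or parabolic, so the matrix in parentheses always has rank one. Its kernel is therefore analytic in $b$.

At a boundary marked point, choose a half-plane $\operatorname{Re}z\ge0$ close to the pole, on which $\phi_0=dz^2$ and whose positive real axis tends to the marked point. Along this axis use the gauge $\chi$ of $\phi_0$. The system for $\phi_b$ at $t=0$ reads $\chi'=(-H+E_b)\chi$. By Step 1, $E_b$ is uniformly small and is analytic in $b$ in the sup norm on $[0,\infty)$.

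Equation (7) for a bounded $p$ takes the form
$$p(x)=-\int_x^\infty e^{-2(x'-x)}\big(E_{21}+(E_{22}-E_{11})p-E_{12}p^2\big)\,dx',\qquad E=E_b.$$
This is a contraction on a small ball, so it has a small solution that is analytic in $b$. The corresponding flat section decays. By §2.2, the developed axis converges to a point that is analytic in $b$.

For small $b$, the ratio $\phi_b/\phi_0$ is uniformly close to $1$ on the half-plane. So in the natural coordinate of $\phi_b$, a tail of the axis has argument at most $\pi/15$ in absolute value, and it lies in a sector that is an $\epsilon$-region. By Lemma 2, its limit equals that of the horizontal rays of $\phi_b$ in this sector. By (F3), the limit is the ideal vertex.

The shear coordinates of a fixed triangulation are logarithms of cross ratios of these vertices. Hence $\Psi$ is real analytic. ∎

## 5. An estimate uniform in the twistor parameter

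Give $\operatorname{Hom}(\Gamma,\mathbb C)$ the dual norm, so that $|x_\gamma|\le\|x\|\,\|\gamma\|$. Complete saddle-free differentials form an open set, on which the strip decomposition is locally constant and $Z$ is a local coordinate [BS, §4]. In particular, generic differentials are dense in this set.

**Proposition 5.** *Let $\theta$ be regular for $\phi$. For large $R$, the function $x^\theta$ extends holomorphically to $|\operatorname{Im}t-\theta|<\pi/3$, and there $\|x^\theta-x^{\rm sf}\|\le CRe^{-\delta R}$ for some $\delta>0$. All constants are locally uniform in $\phi$.*

*Proof.* Rotate so that $\theta=0$. Let $2\delta$ be smaller than the height of every horizontal strip of $\phi$. We work with $R^2\phi$ on $\widetilde S$.

Fix a strip with standard class $\gamma$. Let $v_1,\dots,v_4$ be the marked points of its quadrilateral in counterclockwise order, with the strip running from $v_1$ to $v_3$. Indices are taken modulo $4$. The zero on the lower side has separatrices to $v_1,v_2,v_3$. The zero on the upper side has separatrices to $v_3,v_4,v_1$.

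The side $v_jv_{j+1}$ corresponds to a strip or half-plane adjacent to one of these zeros. Let $o_j$ be the point in it at vertical distance $\delta R$ from that zero. Near the separatrices to $v_j$, use a natural coordinate $z_j$ that increases towards $v_j$. With suitable origins,
$$z_j(o_{j-1})=-i\delta R,\qquad z_j(o_j)=\begin{cases}i\delta R+RZ_\gamma/2,&j=1,3,\\ i\delta R,&j=2,4.\end{cases}\tag{13}$$

Join $o_{j-1}$ to $o_j$ by a path $c_j$ of length $O(R)$. It runs horizontally to $\operatorname{Re}z_j=(|Z_\gamma|+\delta)R$, then vertically, then horizontally back. This path is covered by two horizontal rays and a half-strip, all at distance at least $\delta R$ from the zeros. For large $R$ these are $\epsilon$-regions with $\epsilon=Ce^{-\delta R}$.

By Lemma 2, the three regions give the same flat section $\psi_j$, whose line is holomorphic in $t\in\Pi$. Let $a_j$ be its component $\chi_1$ in the coordinate $z_j$. At $o_j$ we have $dz_{j+1}=-dz_j$, and so
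$$\psi_j\wedge\psi_{j+1}=\pm i\,a_j(o_j)\,a_{j+1}(o_j)\,\big(1+O(\epsilon^2)\big).$$
By (6),
$$a_j(o_j)/a_j(o_{j-1})=\exp\Big(-\int_{c_j}\Lambda+O(R\epsilon)\Big).$$
By (13), $\sum_j(-1)^{j+1}\int_{c_j}dz_j=RZ_\gamma$. Combining these three statements,
$$Y(t):=\frac{(\psi_1\wedge\psi_2)(\psi_3\wedge\psi_4)}{(\psi_2\wedge\psi_3)(\psi_1\wedge\psi_4)}=\pm\exp\big(x^{\rm sf}_\gamma(t)+O(R\epsilon)\big)\tag{14}$$
uniformly on $\Pi$, with a holomorphic error term and a constant sign.

A tail of each horizontal ray to $v_j$ lies in an $\epsilon$-region $\{|\arg(z_j-z')|\le\delta'\}$ for some $z'$ and some $\delta'>0$. At a double pole this uses that the residue is not real, which holds because $\phi$ is saddle-free. For small $\tau$, this region contains horizontal rays of $e^{-2i\tau}\phi$, and $\psi_j$ decays along them. The signed WKB triangulation is unchanged for such $\tau$.

By §2.2 and (F3), $Y(i\tau)=\exp x^0_\gamma(i\tau)$ for small $\tau$. So the sign in (14) is $+$, and its exponent equals $x^0_\gamma(i\tau)$ for small $\tau$. By Theorem A this equality holds for all $|\tau|<\pi/3$.

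Finally, $x^0_\gamma$ and $x^{\rm sf}_\gamma$ are real on the imaginary axis. Schwarz reflection extends the function and the estimate to the whole strip. ∎

## 6. Proof of Theorem B

Constants in this section are uniform for $\phi$ in a small neighbourhood $\mathcal N$ of $\phi_0$.

### 6.1. Counting

No saddle connection $\sigma$ is horizontal. None enters a half-plane, since it could not leave again. So $\sigma$ crosses some number $n$ of horizontal strips.

Slide the crossing points along the separatrices to the zeros. This homotopes $\sigma$ to a chain of $n$ standard saddle connections. Lifting to the spectral cover shows that its class is the sum of the corresponding standard classes, so $\|\sigma\|=n$. Flat geodesics are unique in their homotopy classes, so there are at most $C3^n$ such $\sigma$.

The class of a cylinder is the sum of the classes along one boundary component, and each saddle connection borders at most two cylinders. Hence, for some $\kappa>0$ and all $\beta\in\Gamma_+$,
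$$\kappa\|\beta\|\le\operatorname{Im}Z_\beta\le|Z_\beta|\le C\|\beta\|,\qquad\sum_{\|\beta\|\le n}|\Omega(\beta)|\le C3^n.\tag{15}$$
Also $|Z_\beta|\ge m$. For fixed $K$, bounded $\mu$ and large $R$, it follows that
$$\sum_{|Z_\beta|\ge\mu}|\Omega(\beta)|\,e^{K\|\beta\|-R|Z_\beta|}\le Ce^{-\mu R}.\tag{16}$$
Indeed, $R|Z_\beta|\ge(R-R_1)\mu+R_1\kappa\|\beta\|$ for $R\ge R_1$, and we may fix $R_1$ large.

### 6.2. Wall-crossing

For a phase $\vartheta$ and $x\in\operatorname{Hom}(\Gamma,\mathbb C)$ put
$$J_\vartheta(x)_\gamma=\sum_{\beta:\ \vartheta_\beta=\vartheta}\Omega(\beta)\langle\gamma,\beta\rangle\log\big(1-\xi(\beta)e^{x_\beta}\big).$$
For regular $\theta<\theta'<\theta+\pi$, let $\mathcal U_L(\theta,\theta')$ be the interior of the convex set
$$\{x:\ \operatorname{Re}x_\beta\le-L\|\beta\|\ \text{ for all active }\beta\text{ with }\vartheta_\beta\in(\theta,\theta')\}.$$
Only finitely many phases in $(\theta,\theta')$ carry an active class with $|Z_\beta|<n$. Let $\mathbf S_n^{\theta,\theta'}$ be the composition of the maps $\mathrm{id}+J_\vartheta$ over these phases, with the smallest phase applied first.

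We use the following theorem, written here in logarithmic coordinates.

**Wall-crossing theorem** ([A2, Theorem 6.1]; the convergence is due to [Br]). *Let $\phi$ be complete and generic, on a surface other than a once-punctured closed surface. For sufficiently large $L$, the maps $\mathbf S_n^{\theta,\theta'}$ converge on the real points of $\mathcal U_L(\theta,\theta')$ to the change of chart $\ell^{\theta'}\circ(\ell^\theta)^{-1}$.*

For a single non-closed saddle connection $\beta$, this is the flip formula $X_\gamma\mapsto X_\gamma(1+X_\beta)^{\langle\gamma,\beta\rangle}$.

We first make the domain uniform in $\phi$. On $\mathcal U_L$ with $L\ge1$,
$$\|J_\vartheta\|\le a_\vartheta:=C\sum_{\vartheta_\beta=\vartheta}|\Omega(\beta)|\,\|\beta\|\,e^{-L\|\beta\|}.$$
By (15) we can fix $L$ so that $\sum_\vartheta a_\vartheta\le1$, the sum being over all phases modulo $2\pi$. Then every $\mathbf S_n^{\theta,\theta'}$ is holomorphic on $\mathcal U_{L+2}$ and moves points by at most $1$. By Vitali's theorem these maps converge on all of $\mathcal U_{L+2}$. By real analyticity, the limit is the change of chart at all its real points.

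Choose $0=\theta_0<\dots<\theta_N=\pi$, regular throughout $\mathcal N$, with gaps less than $\pi/12$. Set $\theta_{j+N}=\theta_j+\pi$ and $\Pi_j=\{|\operatorname{Im}t-\theta_j|<\pi/4\}$.

We have $x^{\rm sf}_\beta(t)=-R|Z_\beta|\cosh(t-i\vartheta_\beta)$. For large $R$, Proposition 5 and (15) therefore give
$$\operatorname{Re}x^{\theta_j}_\beta(t)\le(1-\kappa R/2)\|\beta\|$$
for $t\in\Pi_j$ and active $\beta$ with $\vartheta_\beta\in(\theta_j,\theta_{j+1})$. So $x^{\theta_j}(t)\in\mathcal U_{L+2}(\theta_j,\theta_{j+1})$ for $R\ge R_0$.

For regular $\theta\in[\theta_j,\theta_{j+1}]$, put $x^{\theta,n}=\mathbf S_n^{\theta_j,\theta}(x^{\theta_j})$. These functions converge on $\Pi_j$ to a holomorphic extension of $x^\theta$, with
$$\|x^\theta-x^{\rm sf}\|\le2.\tag{17}$$

For regular $\theta<\theta'$ in this interval, $\|x^{\theta',n}-x^{\theta,n}\|\le\sum_{\theta<\vartheta<\theta'}a_\vartheta$. So the one-sided limits in $\theta$ exist uniformly in $n$ and $t$, and they commute with $n\to\infty$. Dominated convergence in the telescoping sum gives
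$$x^{\theta'}-x^\theta=\sum_{\theta<\vartheta<\theta'}J_\vartheta(x^{\vartheta-}).$$

By genericity, active classes of the same phase pair to zero. So $x^\theta_\beta$ does not jump at $\vartheta_\beta$, and $\hat x_\beta$ exists. Put $f_\beta=\log(1-\xi(\beta)e^{\hat x_\beta})$. This function is holomorphic and $O(e^{-L\|\beta\|})$ on $\Pi_j$, which contains the strip $|\operatorname{Im}t-\vartheta_\beta|\le\pi/6$. On $\Pi_j$ we have
$$x^{\theta'}_\gamma-x^\theta_\gamma=\sum_{\theta<\vartheta_\beta<\theta'}\Omega(\beta)\langle\gamma,\beta\rangle f_\beta .\tag{18}$$

### 6.3. The integral equation

Put $y^\theta=x^\theta-x^{\rm sf}$. Increasing the phase by $\pi$ returns the same differential, with a changed marking and signing, and with $\sqrt\phi$ replaced by $-\sqrt\phi$. By equivariance of $\Psi$,
$$y^{\theta+\pi}(t+i\pi)=-y^\theta(t).\tag{19}$$

Fix a regular $\theta$ and a point $t$ with $\operatorname{Im}t=\theta$. For regular $\theta'\in[\theta,\theta+\pi]$ define
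$$I(\theta')=\int_{\mathbb R+i\eta}\frac{y^{\theta'}_\gamma(t')}{\sinh(t'-t)}\,dt',\qquad\eta\in(\theta,\theta+\pi),\quad|\eta-\theta'|<\pi/6 .$$
By (17) and Cauchy's theorem, this does not depend on $\eta$.

The integral $I(\theta)$ runs just above $t$. By (19), $I(\theta+\pi)$ is the integral of the same function just below $t$. Hence
$$I(\theta+\pi)-I(\theta)=2\pi i\,y^\theta_\gamma(t).$$

Now subdivide $[\theta,\theta+\pi]$ at the points $\theta_j$. On each piece apply (18), integrate term by term, and move each contour to $\mathbb R+i\vartheta_\beta$. This gives
$$I(\theta+\pi)-I(\theta)=\sum_{\theta<\vartheta_\beta<\theta+\pi}\Omega(\beta)\langle\gamma,\beta\rangle\int_{\mathbb R+i\vartheta_\beta}\frac{f_\beta(t')}{\sinh(t'-t)}\,dt'.$$
By (19), each term is unchanged under $(\beta,\vartheta_\beta)\mapsto(-\beta,\vartheta_\beta+\pi)$. So we may sum over $\Gamma_+$ instead. This proves (1).

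Each contour can be moved a distance $\pi/12$ away from the nearest pole of the kernel. So each integral is $O(e^{-L\|\beta\|})$, uniformly in $t$. This gives absolute convergence. It also allows us to let $\theta\to\vartheta_\gamma$ in (1), which gives the closed system in part 2.

### 6.4. Uniqueness and iteration

Write $y_\beta(s)=(\hat x_\beta-x^{\rm sf}_\beta)(s+i\vartheta_\beta)$ and $M_\beta=R|Z_\beta|$. The closed system has the form $y=\mathcal G(y)$. The map $\mathcal G$ is built from the functions
$$f_\beta=\log\big(1-\xi(\beta)e^{-M_\beta\cosh s+y_\beta(s)}\big)$$
and from convolutions with $1/\sinh(s\pm i\delta)$, where $0<\delta<\pi$. A contour shift gives
$$\int_{\mathbb R}\frac{e^{iks}\,ds}{\sinh(s+i\delta)}=-\frac{i\pi e^{k(\delta-\pi/2)}}{\cosh(\pi k/2)}.$$
So these convolutions have norm at most $2\pi$ on $H^1(\mathbb R)$, however close two phases are.

Consider the unit ball for the norm $|||y|||=\sup_\beta\|y_\beta\|_{H^1}/\|\beta\|$. The space $H^1(\mathbb R)$ is an algebra, its norm dominates the sup norm, and $\|e^{-M\cosh s}\|_{H^1}\le CM^{1/4}e^{-M}$ for $M\ge1$. So on this ball, for large $R$, both $\|f_\beta\|_{H^1}$ and the Lipschitz constant of $y_\beta\mapsto f_\beta$ are at most
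$$CM_\beta^{1/4}e^{3\|\beta\|-M_\beta}.\tag{20}$$
By (15) and (16), the values and the Lipschitz constant of $\mathcal G$ on the ball are $O(R^{1/4}e^{-mR})$. For large $R$, the map $\mathcal G$ is thus a contraction of the ball.

It remains to check that the solution of §6.3 lies in the ball. By (17) and Cauchy's estimate, it satisfies $|y_\beta|\le2\|\beta\|$ and $|y_\beta'|\le C\|\beta\|$. These bounds also imply the bound (20) for $\|f_\beta\|_{H^1}$. The equation $y=\mathcal G(y)$ then gives
$$|||y|||\le CR^{1/4}e^{-mR}.\tag{21}$$
So this solution is the unique fixed point in the ball. ∎

## 7. Proof of Theorem C

**Generic $\phi$.** Take $\theta=0$ and $t=0$ in (1). By (15), the numbers $\sin\vartheta_\beta$ are bounded below, so the kernels are uniformly bounded. By (21),
$$\big|f_\beta+\xi(\beta)e^{-M_\beta\cosh s}\big|\le CR^{1/4}e^{-mR}\,e^{3\|\beta\|-M_\beta\cosh s}.$$
Also $\int_{\mathbb R}e^{-M\cosh s}ds\le CM^{-1/2}e^{-M}$. By (16), replacing each $f_\beta$ by $-\xi(\beta)e^{-M_\beta\cosh s}$ changes (1) by $O(e^{-2mR})$. So does discarding the classes with $|Z_\beta|\ge2m$.

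The even part of $1/\sinh(s+i\vartheta)$ is $-i\sin\vartheta\cosh s/(\sinh^2s+\sin^2\vartheta)$. Therefore
$$\log X_\gamma(R)+R\operatorname{Re}Z_\gamma=\sum_{\beta\in\Gamma_+,\ |Z_\beta|<2m}\xi(\beta)\Omega(\beta)\langle\gamma,\beta\rangle\,\mathcal K(RZ_\beta)+O(e^{-2mR}).$$

Suppose $|Z_\beta|<2m$ and $\langle\gamma,\beta\rangle\ne0$. We claim that $-\xi(\beta)\Omega(\beta)$ is the number of saddle connections of class $\beta$. Each non-closed one contributes $1$.

A closed saddle connection makes angles $\pi$ and $2\pi$ at its zero. It is a full boundary component of exactly one cylinder, which lies on the side of angle $\pi$. That cylinder is nondegenerate, because the class of a degenerate cylinder lies in the kernel of the intersection form.

Conversely, a nondegenerate cylinder of class $\beta$ has circumference less than $m$, and every saddle connection has length at least $m/2$. So each of its two boundary components is a single closed saddle connection. The cylinder contributes $2$, which proves the claim.

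Thus (2) holds for generic $\phi$, with constants uniform in $\mathcal N$.

**Arbitrary $\phi$.** Choose generic $\phi_n\to\phi$ and keep $R\ge R_0$ fixed. The left side of (2) converges, by continuity of $\Psi$.

Each saddle connection of $\phi$ persists for large $n$, with the same class. By §6.1, saddle connections of $\phi_n$ of bounded length lie in finitely many homotopy classes. Along a subsequence they converge to concatenations of saddle connections of $\phi$. Hence $m(\phi_n)\to m(\phi)$. Moreover, a limit of length less than $m$ is a single saddle connection.

So the sum in (2) for $\phi_n$ converges to the sum for $\phi$, apart from boundedly many terms with $|Z_\sigma|\to2m$. In the limit these terms are $O(e^{-2mR})$, with constants independent of $R$. This proves (2) for $\phi$.

Finally, Laplace's method gives
$$\mathcal K(Me^{i\vartheta})=\frac{e^{-M}}{\sqrt{2\pi M}\,\sin\vartheta}\big(1+O(M^{-1})\big),$$
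which yields the last formula of the theorem. ∎
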